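\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\car}{\mathsf c}
\newcommand{\Cyl}{\mathsf C}
\newcommand{\dbl}{\mathbin{\#}}

\begin{document}

\title{On determinant lines and chiral gauge theories in two dimensions}
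\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The anomaly of a multiplet of Weyl fermions obstructs the descent of a determinant line to the space of gauge orbits. We prove that in two dimensions, for a compact simply connected gauge group, nothing else obstructs quantization. The fermionic amplitudes of any anomaly-free multiplet can be integrated against the Yang-Mills measure, and the result is a unitary field theory which obeys Segal's sewing law on Riemannian spin surfaces of every genus. On the way we show that Quillen's zeta function formula makes sense for almost every connection, although these connections are only distributions.
\end{abstract}
\maketitle

Let $X$ be a closed Riemannian spin surface, $G$ a compact Lie group, and $R_+,R_-$ unitary representations of $G$. Weyl fermions of the two chiralities with values in $R_\pm$ have a partition function which is a section of a determinant line bundle over the space of $G$-connections on $X$. That bundle carries a metric and a covariant derivative \cite{Q,BF}, and Freed \cite{F1} computed the moment map for the action of gauge transformations. At a connection with curvature $F$ it is a nonzero multiple of $v\mapsto\int_X\tr_{R_+}(vF)-\tr_{R_-}(vF)$. This is the anomaly. Unless it vanishes, the bundle with its covariant derivative does not descend to the space of gauge orbits.

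The reason to descend is to integrate over the orbits, and an anomaly is an obstruction only to this step \cite{F2}. Here we prove the converse in two dimensions. If $G$ is simply connected and the anomaly vanishes, then the integral converges on every compact surface, with or without boundary, and defines a field theory in the sense of Segal \cite{S,KS}. There are Hilbert spaces, trace class amplitudes which compose under sewing, reflection positivity, and a self-adjoint Hamiltonian. The result is nonperturbative and holds for all values of the coupling.

The Yang-Mills measure without matter is due to Driver, Sengupta, and L\'evy \cite{Dr,Se,L1,L2}. Chevyrev \cite{Ch} realized it on the torus as a random distribution of almost zero regularity; for further realizations see \cite{CKM,DN,CDGRT}. Abelian theories with fermions are treated in \cite{Sei,FMR}, and \cite{KK} sketches a construction of $SU(2)$ chromodynamics. The nonabelian theory with a Higgs field was recently constructed on the torus \cite{BCHZ}. The sewing law is known for free fermions \cite{S,T}, for $P(\phi)_2$ \cite{Pi}, and for Liouville theory \cite{GKRV}. We know of no earlier proof of it for a nonabelian gauge field with matter, chiral or not.

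The proof has two parts. In the first we extend Segal's free fermion amplitudes to distributional connections. Their norms are fixed by determinants on doubled surfaces, and when the anomaly vanishes their phases are fixed by holomorphy. In the second we show that those norms are integrable. We write the logarithm of the determinant as an integral over scales of traces which are nonnegative and, by finite propagation speed, strictly local. The Yang-Mills measure makes the local pieces essentially independent.

\subsection*{The gauged theory}

Fix a compact, connected, simply connected Lie group $G$, an invariant inner product on $\fg$ (the coupling constants), and finite dimensional unitary representations $R_\pm$. We assume throughout that they are \emph{anomaly-free}:
\begin{equation}\label{eq:free}
\dim R_+=\dim R_-,\qquad \tr_{R_+}(v^2)=\tr_{R_-}(v^2)\quad\text{for all }v\in\fg.
\end{equation}
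This says that the degree four component of $\hat A\cdot(\ch R_+-\ch R_-)$ is zero. The second equation is the vanishing of the moment map, and the first can always be arranged by adding trivial representations. The case $R_+=R_-$ is chromodynamics with massless quarks. A chiral example is $G=SU(2)$ with four doublets against a triplet and five singlets.

Let $Y$ denote a closed Riemannian spin 1-manifold, with spinor bundle $S_Y$ and Dirac operator $D_Y$. A \emph{bordism} $\Sigma\colon Y_0\to Y_1$ is a compact Riemannian spin surface whose boundary has product collars $Y_0\times[0,\epsilon)$ and $Y_1\times(-\epsilon,0]$. On a collar both half-spinor bundles are identified with $S_Y$, and the Dirac operator from positive to negative spinors is $\partial_t+D_Y$. The \emph{mirror} $\bar\Sigma\colon Y_1\to Y_0$ is the same surface with the orientation reversed and the half-spinor bundles exchanged.

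For a representation $R$, split $V=L^2(Y;S_Y\otimes R)$ as $V^{<0}\oplus V^{\ge0}$ by the spectrum of $D_Y$. The Fock space $\cF_R(Y)$ is a super Hilbert space with odd operators $\car(v)$, linear in $v\in V$, which obey the canonical anticommutation relations. It is generated by an even vacuum killed by $\car(V^{<0})$ and $\car(V^{\ge0})^*$. The group $G^Y=G^{\pi_0Y}$ acts on it, fixing the vacuum. Let $\cK(Y)$ be the space of Hilbert-Schmidt operators $\cF_{R_-}(Y)\to\cF_{R_+}(Y)$, and set
\begin{equation}\label{eq:H}
\cH(Y)=L^2\bigl(G^Y;\cK(Y)\bigr)^{G^Y}.
\end{equation}
Here $G^Y$ acts on itself by conjugation, and Haar measures have mass one.

Let $p_t$ be the heat kernel of $\frac12\Delta$ on $G$. The Yang-Mills measure $\mu_\Sigma$ is a finite measure on the multiplicative $G$-valued functions $U$ of piecewise geodesic paths in $\Sigma$. It is characterized as follows \cite{L1,L2}. For each geodesic graph which contains $\partial\Sigma$ and whose faces $\phi$ are disks, the edge variables are distributed by
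\begin{equation}\label{eq:YM}
\prod_\phi p_{|\phi|}\bigl(U(\partial\phi)\bigr)\prod_e dU(e),
\end{equation}
where $|\phi|$ is the area. Write $u_i\in G^{Y_i}$ for the boundary holonomies.

We will attach to almost every $U$ a distributional connection $A$, and to $A$ a free fermion amplitude $\Xi_\Sigma(A)\colon\cK(Y_0)\to\cK(Y_1)$. The gauged theory is
\begin{equation}\label{eq:Z}
\langle F_1,Z(\Sigma)F_0\rangle=\int\bigl\langle F_1(u_1),\,\Xi_\Sigma(A)F_0(u_0)\bigr\rangle\,d\mu_\Sigma,\qquad F_i\in\cH(Y_i).
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:free}. Then \eqref{eq:Z} converges absolutely and defines an even trace class operator $Z(\Sigma)\colon\cH(Y_0)\to\cH(Y_1)$, natural for isomorphisms of bordisms. Moreover:
\begin{enumerate}
\item[(i)] $\cH$ and $Z$ take disjoint unions to tensor products.
\item[(ii)] $Z(\Sigma_2\circ\Sigma_1)=Z(\Sigma_2)Z(\Sigma_1)$.
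\item[(iii)] $Z(\bar\Sigma)=Z(\Sigma)^*$.
\item[(iv)] $Z(Y\times[0,t])=e^{-tH}$ for a self-adjoint operator $H$ on $\cH(Y)$ which is bounded below and has discrete spectrum.
\item[(v)] If $X$ is closed, then almost surely the zeta functions of the Dirac operators on $R_\pm$ continue to $0$, and $|\Xi_X(A)|$ is the product of the Quillen norms of the two determinants. It lies in $L^p(\mu_X)$ for all $p<\infty$.
\end{enumerate}
\end{theorem}

\noindent
By (iv) no state in \eqref{eq:H} is null. Below, $C$ and $c$ are positive constants which may depend on $G$, $R_\pm$, and the surface.

\subsection*{Determinants of rough Dirac operators}

In this section and the next, $R$ is either of $R_\pm$, and connection forms take values in $\fg\oplus i\RR$. The second summand acts by scalars and serves only to normalize a phase. By \eqref{eq:free} the trace forms of $R_\pm$ agree on this larger algebra. Let $\{e_i\}$ be a basis which is orthonormal on $\fg$.

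Write $\cC^s=B^s_{\infty,\infty}$ for H\"older spaces and $H^s$ for Sobolev spaces. We use the following standard facts \cite[Ch.~4]{RS}, where $0<s<s'<1$. Elements of $\cC^{s'}$ multiply $\cC^{\pm s}$ and $H^{\pm s}$. Elements of $\cC^{-s}$ multiply $H^{s'}$ into $H^{-s'}$. The indicator function of a smoothly bounded domain multiplies $\cC^{-s}$, and also $H^s$ if $s<1/2$.

Fix $\kappa=10^{-4}$ and $\alpha=1-\kappa$. For a closed surface $X$, let $\cA_X$ be the closure of the smooth connection forms in $\cC^{-1/5}$, with norm $\|\cdot\|$. A \emph{gauge transformation} is a $\cC^\alpha$ map $k\colon X\to G$, acting by $k\cdot A=kAk^{-1}-dk\,k^{-1}$.

For $A\in\cA_X$ and $2/9\le s\le7/9$, the Dirac operator $D_A\colon H^s\to H^{s-1}$ is a compact perturbation of $D_0$, and its kernel lies in $H^{7/9}$. For $s=1/2$ it is symmetric, so $D_A\pm i$ are invertible. Hence it defines a self-adjoint operator on $L^2$ whose resolvent lies in the Schatten class $S_3$. Gauge transformations conjugate it. Its restriction $D'_A$ to positive spinors has index zero. It is a complex affine function of the $(0,1)$-part of $A$, which we use to make $\cA_X$ a complex Banach space.

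Fix an even Schwartz function $f\ge0$ with $f(0)=1$ whose Fourier transform is supported in $[-1,1]$. We can write
\[
f(x)=(x-i)^{-3}\sum_{n\in\mathbb Z}f_n\Bigl(\frac{x+i}{x-i}\Bigr)^n
\]
with $f_n$ rapidly decreasing. The resolvent depends analytically on the operator $D\colon H^{1/2}\to H^{-1/2}$, and the Cayley transform of a symmetric $D$ is unitary. So $f(D)$ is a smooth trace class valued function of the symmetric operator $D$, with locally bounded derivatives.

For $\ell>0$ and $o\in X$, let $\chi_{o,\ell}(y)$ be $\ell^2/|B(y,\ell)|$ on the ball $B(o,\ell)$ and zero elsewhere. Define
\begin{equation}\label{eq:tau}
\tau_A(o,\ell)=\Tr\bigl(\chi_{o,\ell}f(\ell D_A)\bigr)\ge0,\qquad
\Theta_A(\ell)=\Tr f(\ell D_A)=\ell^{-2}\int_X\tau_A(o,\ell)\,do.
\end{equation}
For small $\ell$, normal coordinates divided by $\ell$ identify $B(o,10\ell)$ with the ball $B_{10}$ in the torus $\TT=(\RR/30\mathbb Z)^2$.

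\begin{lemma}\label{lem:local}
There is a bounded symmetric bilinear form $Q$ on real 1-forms on $\TT$, for the norm $\|\cdot\|$, with the following properties. First, $Q(a,\cdot)=0$ if $da=0$ on $B_3$. Second, if $\ell$ is small and $A$ is gauge equivalent on $B_3$ to a form $a=a^ie_i\in\cA_\TT$ of small norm, then
\[
\tau_A(o,\ell)=\tau_0(o,\ell)+\tr_R(e_ie_j)\,Q(a^i,a^j)+O\bigl(\ell\|a\|^2+\|a\|^3\bigr).
\]
Also $\tau_0(o,\ell)\le C$.
\end{lemma}

\begin{proof}
For smooth $A$ the operator $f(\ell D_A)$ is a superposition of the $e^{i\ell sD_A}$ with $|s|\le1$. By finite propagation speed \cite{CGT}, $\tau_A(o,\ell)$ depends only on the metric and the connection near the closure of $B(o,2\ell)$. By continuity this holds for all $A$. As $\tau$ is gauge invariant, we may compute it on $\TT$ at scale one. There we use the connection $a$ and a metric which is the rescaled one on $B_3$ and is within $O(\ell^2)$ of the flat metric in every $C^k$. Identify spinors by orthonormal frames and half-densities. The Dirac operator is then a small symmetric perturbation of the flat one, and $\chi_{o,\ell}$ is within $O(\ell^2)$ of a fixed function.

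Expand to second order in $a$. All factors other than $a$ act trivially on $R$, so the linear and quadratic terms are scalar expressions multiplied by $\tr_Re_i$ and $\tr_R(e_ie_j)$. For a scalar connection, charge conjugation takes $D_a$ to $\pm D_{-a}$. Since $f$ is even, the linear term vanishes. Passing to the flat metric changes the quadratic term by $O(\ell\|a\|^2)$, and the flat term defines $Q$. Its first property follows from locality and scalar gauge invariance.
\end{proof}

Call $A$ \emph{tame} if, on each component of $X$,
\begin{equation}\label{eq:tame}
\Theta_A(\ell)=b_0\ell^{-2}+b+E(\ell),\qquad \int_0^1|E(\ell)|\,\ell^{-1-\eta}\,d\ell<\infty
\end{equation}
for some constants $b_0,b$ and some $\eta>0$. For $A=0$ this is the classical expansion, with $E=O(\ell)$. Every smooth $A$ is then tame, since $\|a\|=O(\ell^2)$ in radial gauge.

Let $\zeta$ be the zeta function of $D_A^2$, and let $\tilde f(z)=\int_0^\infty f(x)x^{z-1}dx=1/z+\gamma+O(z)$. Then
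\[
\tilde f(z)\,\zeta(z/2)=\int_0^\infty\bigl(\Theta_A(\ell)-\dim\ker D_A\bigr)\ell^{z-1}d\ell .
\]
So if $A$ is tame, $\zeta$ continues meromorphically past $0$ and is regular there. Put $\delta(A)=e^{-\zeta'(0)/4}$ if $D_A$ is invertible, and $\delta(A)=0$ otherwise. This is the Quillen norm of $\det D'_A$. Comparison of constant terms gives, for every $\ell>0$,
\begin{equation}\label{eq:det}
\delta(A)=\delta_\ell(A)\,\exp\Bigl(\frac{b_0}{4\ell^2}+\frac b2(\gamma-\log\ell)-\frac12\int_0^\ell E(y)\frac{dy}y\Bigr),
\end{equation}
where
\[
\delta_\ell(A)=\exp\Bigl(-\frac12\int_\ell^\infty\Theta_A(y)\frac{dy}y\Bigr)\in[0,1].
\]
The function $\delta_\ell$ is continuous on all of $\cA_X$ and vanishes exactly where $D_A$ has a kernel. To see this, separate the finitely many eigenvalues near zero from the rest.

For bordisms $\Sigma,\Sigma'\colon Y_0\to Y_1$, let $\Sigma\dbl\Sigma'$ be the closed surface obtained by gluing $\Sigma$ to $\bar\Sigma'$. Spinors are matched by $+1$ along $Y_1$ and by $-1$ along $Y_0$. The \emph{double} of $\Sigma$ is $\Sigma\dbl\Sigma$.

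A \emph{smooth} connection on a bordism will mean one whose form is supported in the interior. Let $\cA_\Sigma$ be the closure of these in $\cC^{-1/5}$. Multiplication by $1_\Sigma$ projects $\cA_{\Sigma\dbl\Sigma}$ onto $\cA_\Sigma$, since $L^{10}\subset\cC^{-1/5}$. It follows that an element of $\cA_\Sigma$ is determined by its restriction to the interior, that gauge transformations on $\Sigma$ act on $\cA_\Sigma$, and that $\cA_{\Sigma_2\circ\Sigma_1}=\cA_{\Sigma_1}\oplus\cA_{\Sigma_2}$. We write $A\dbl A'$ for the glued connection on $\Sigma\dbl\Sigma'$, and we call $A\in\cA_\Sigma$ tame if $A\dbl A$ is.

\begin{lemma}\label{lem:cancel}
Uniformly on bounded sets of connections, as $\ell\to0$:
\begin{enumerate}
\item[(i)] $2\Theta_{A\dbl A'}-\Theta_{A\dbl A}-\Theta_{A'\dbl A'}=O(\ell^{3/5})$;
\item[(ii)] on a closed surface, the traces $\Theta_A$ for $R_+$ and $R_-$ differ by $O(\ell^{2/5})$.
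\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinates of Lemma~\ref{lem:local} a cutoff of $A$ has norm $O(\ell^{4/5})$. In (ii) the terms of order zero and two cancel by \eqref{eq:free}, which leaves $O(\ell^{-2}\ell^{12/5})$. In (i) the points farther than $3\ell$ from the seam cancel, because $\tau$ is unchanged on passing to the mirror. The remaining points have area $O(\ell)$. There the metric is flat and each $\tau$ is within $O(\ell^{8/5})$ of the flat $\tau_0$.
\end{proof}

\subsection*{Sewing Weyl fermions}

We recall the linear algebra of free fermions \cite{PS,S,T}. The Hilbert-Schmidt operators $\cF_R(Y_0)\to\cF_R(Y_1)$ form the Fock space of $V_0\oplus V_1$ polarized by $V_0^{\ge0}\oplus V_1^{<0}$. The restricted Grassmannian consists of the closed subspaces $\Lambda$ whose orthogonal projection $P_\Lambda$ differs from that of the polarization by a Hilbert-Schmidt operator. For such a $\Lambda$ the equations
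\begin{equation}\label{eq:intertwine}
\begin{aligned}
\car(\psi_1)T&=(-1)^{|T|}T\car(\psi_0), &(\psi_0,\psi_1)&\in\Lambda,\\
\car(\phi_1)^*T&=(-1)^{|T|}T\car(\phi_0)^*, &(-\phi_0,\phi_1)&\in\Lambda^\perp
\end{aligned}
\end{equation}
define a line of homogeneous Hilbert-Schmidt operators, which depends holomorphically on $\Lambda$. Unit vectors in the lines of $\Lambda$ and $\Lambda'$ satisfy
\begin{equation}\label{eq:angle}
|\Tr T'^*T|^2=\det\bigl(P_\Lambda P_{\Lambda'}|_\Lambda\bigr).
\end{equation}

For $v=(v_0,v_1)\in V_0\oplus V_1$, let $\partial v$ be the distribution $v_0[Y_0]-v_1[Y_1]$ on the double of $\Sigma$. For $A\in\cA_\Sigma$ define
\[
\Lambda(A)=\{v: D'_A\psi=\partial v\text{ for some }\psi\in H^{2/9}\text{ supported in }\Sigma\}.
\]
This space is gauge covariant. For smooth $A$ it is the usual space of Cauchy data of $D'_A$, and $\Lambda(A)^\perp$ consists of the $(-\phi_0,\phi_1)$ with $\phi$ a negative harmonic spinor \cite{BW}.

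\begin{lemma}\label{lem:cauchy}
The map $A\mapsto\Lambda(A)$ is holomorphic from $\cA_\Sigma$ to the restricted Grassmannian. If $\Sigma$ has no closed component, then $D_{A\dbl A}$ is invertible.
\end{lemma}

\begin{proof}
We may assume there is no closed component. Let $\psi$ be a positive harmonic spinor on the double, so $\psi\in H^{7/9}$. Its restriction to $\bar\Sigma$ is a negative harmonic spinor on $\Sigma$ with boundary values $(-\psi_0,\psi_1)$. Green's formula, which extends to this regularity by continuity, gives $\|\psi_0\|^2+\|\psi_1\|^2=0$. Thus $1_\Sigma\psi$ and $1_{\bar\Sigma}\psi$ are harmonic, and each vanishes on half of the double.

Unique continuation holds for $A$. Indeed, on a small disk a Neumann series gives an invertible matrix $g\in\cC^{4/5}$ with $\bar\partial g+A^{0,1}g=0$, and $g^{-1}$ carries positive harmonic spinors to holomorphic ones. So $\psi=0$, and $D_{A\dbl A}$ is invertible because the index is zero.

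Given $A_0$, choose a smooth $A'$ near it. Then $D'=D'_{A\dbl A'}$ is invertible for $A$ near $A_0$. Let $\Pi_0$ be the Calder\'on projector of the trivial connection. It differs from the projection onto the polarization by a pseudodifferential operator of order $-1$, so by a Hilbert-Schmidt operator. Put
\[
\Pi_Av=\Pi_0v-\bigl((D_0')^{-1}(D'-D_0')(D')^{-1}\partial v\bigr)\big|_{\partial\Sigma}.
\]
The second term is holomorphic in $A$. It factors as
\[
H^{-5/18}(\partial\Sigma)\to H^{-7/9}\to H^{2/9}\to H^{-2/9}\to H^{7/9}\to H^{5/18}(\partial\Sigma),
\]
so it is Hilbert-Schmidt, since $5/9>1/2$. For smooth $A$, and hence by continuity for all $A$, we have $D'\bigl(1_\Sigma(D')^{-1}\partial v\bigr)=\partial\,\Pi_Av$. So $\Pi_A$ maps into $\Lambda(A)$. If $v\in\Lambda(A)$, then $(D')^{-1}\partial v$ is supported in $\Sigma$, whence $\Pi_Av=v$. Thus $\Lambda(A)$ is the image of the idempotent $\Pi_A$, which proves the first assertion.
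\end{proof}

Let $\cL(A)$ be the line \eqref{eq:intertwine} of $\Lambda(A)$. These lines multiply under disjoint union, the line of the mirror is $\cL(A)^*$, and
\[
\cL(A_2)\cL(A_1)\subset\cL(A_1+A_2).
\]
For smooth connections this is immediate from \eqref{eq:intertwine}, since a harmonic spinor on a composite restricts to one on each piece. The general case follows by continuity. If $A$ is tame, call $T\in\cL(A)$ \emph{normalized} when its Hilbert-Schmidt norm satisfies $\|T\|^2=\delta(A\dbl A)$.

We need the gluing formula of Loya and Park \cite{LP}. Cut a closed manifold in two along a hypersurface near which the invertible Dirac operator $D$ is a product. Let $P_1,P_2$ be the orthogonal projections onto the Cauchy data of $D$ on the two sides. Then
\begin{equation}\label{eq:LP}
\det\nolimits_\zeta D^2=c_0\,c_1\,c_2\,\det\bigl(P_1(1-P_2)|_{\operatorname{im}P_1}\bigr).
\end{equation}
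Here $c_0>0$ depends only on the tangential operator, and $c_i>0$ is the zeta determinant of $D^2$ on side $i$ with the boundary condition $P_i$. (In \cite{LP} the last factor is written $\det\frac14(2+U+U^{-1})$, with $U$ the unitary which compares the two sides.)

\begin{lemma}\label{lem:sew}
\leavevmode
\begin{enumerate}
\item[(i)] If $A,A'$ are tame and $T,T'$ are normalized, then $A\dbl A'$ is tame and $|\Tr T'^*T|=\delta(A\dbl A')$.
\item[(ii)] If $A_1,A_2$ are tame and $T_1,T_2$ are normalized, then $A_1+A_2$ is tame on $\Sigma_2\circ\Sigma_1$ and $T_2T_1$ is normalized.
\item[(iii)] For arbitrary $A_1,A_2$, the product $\cL(A_2)\cL(A_1)$ is nonzero if the Dirac operator is invertible on the closed components of $\Sigma_2\circ\Sigma_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Closed components of the pieces factor out, so assume there are none. We claim that for all $A,A'$ and all nonzero $T\in\cL(A)$, $T'\in\cL(A')$,
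\begin{equation}\label{eq:four}
\lim_{\ell\to0}\frac{\delta_\ell(A\dbl A')^2}{\delta_\ell(A\dbl A)\,\delta_\ell(A'\dbl A')}=\frac{|\Tr T'^*T|^2}{\|T\|^2\|T'\|^2}.
\end{equation}
By Lemma~\ref{lem:cancel}(i) the limit exists and is continuous in $A,A'$. The same lemma and \eqref{eq:det} show that if $A,A'$ are tame, then so is $A\dbl A'$, and the limit is the corresponding ratio of the $\delta$'s. So \eqref{eq:four} implies (i), and it suffices to prove it for smooth connections.

If $D_{A\dbl A'}$ has a kernel, then $\Lambda\cap\Lambda'^\perp\ne0$ and both sides vanish. Otherwise apply \eqref{eq:LP}. After a sign change on the negative spinors along $Y_0$, the Cauchy data of the full Dirac operator are $\Lambda\oplus\Lambda^\perp$ on $\Sigma$ and $\Lambda'^\perp\oplus\Lambda'$ on $\bar\Sigma'$. The pairs $(\Lambda,\Lambda')$ and $(\Lambda^\perp,\Lambda'^\perp)$ have the same nonzero principal angles, so the last factor in \eqref{eq:LP} is the square of \eqref{eq:angle}. Now divide the product of \eqref{eq:LP} for $A\dbl A'$ and $A'\dbl A$ by the product for the two doubles. The constants cancel. Since $\det_\zeta D^2=\delta^4$, and $A'\dbl A$ is the mirror of $A\dbl A'$, we obtain \eqref{eq:four}.

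For (ii) and (iii) take $\Sigma=\Sigma_1\sqcup\bar\Sigma_2\colon Y_0\sqcup Y_2\to Y_1\sqcup Y_1$ and $T=T_1\otimes T_2^*$. Let $\Sigma'$ be the same surface with its outgoing boundary reparametrized by the exchange of the two copies of $Y_1$, composed with the spin flip of one copy. This automorphism acts on Fock space as the graded exchange composed with the parity operator of one factor. Call that operator $J$, so that $T'=JT$. Since $T_1T_1^*$ and $T_2^*T_2$ are even,
\[
|\Tr T'^*T|=\bigl|\Tr J^*(T_1T_1^*\otimes T_2^*T_2)\bigr|=\Tr(T_1T_1^*T_2^*T_2)=\|T_2T_1\|^2.
\]
The surface $\Sigma\dbl\Sigma'$ consists of $\Sigma_1,\Sigma_2,\bar\Sigma_2,\bar\Sigma_1$ glued cyclically, with the sign $-1$ along $Y_0$, $Y_2$, and one copy of $Y_1$. The spin flip of the piece which lies between the last two removes both of their signs. So $\Sigma\dbl\Sigma'$ is the double of $\Sigma_2\circ\Sigma_1$. Now (ii) follows from (i), and (iii) from \eqref{eq:four} and Lemma~\ref{lem:cauchy}.
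\end{proof}

We now combine the two chiralities. Write $\delta^\pm$ and $\cL_\pm$ for the objects attached to $R_\pm$. By Lemma~\ref{lem:cancel}(ii), tameness is the same condition for both. Let $\cA^\times_\Sigma\subset\cA_\Sigma$ be the set where both Dirac operators are invertible on the closed components of $\Sigma$.

\begin{proposition}\label{prop:Xi}
For tame $A\in\cA_\Sigma$ there is an even Hilbert-Schmidt operator $\Xi_\Sigma(A)\colon\cK(Y_0)\to\cK(Y_1)$, natural in $\Sigma$, with these properties.
\begin{enumerate}
\item[(i)] $\|\Xi_\Sigma(A)\|^2=\delta^+(A\dbl A)\,\delta^-(A\dbl A)$, and $\Xi_\Sigma/\|\Xi_\Sigma\|$ extends continuously to $\cA_\Sigma^\times$.
\item[(ii)] $\Xi$ takes disjoint unions, compositions, and mirrors to tensor products, compositions, and adjoints.
\item[(iii)] If a gauge transformation $k$ is locally constant on the boundary, with values $k_i\in G^{Y_i}$, then $\Xi_\Sigma(k\cdot A)=k_1\,\Xi_\Sigma(A)\,k_0^{-1}$.
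\end{enumerate}
\end{proposition}

\begin{proof}
On a closed surface of genus $g$, a generic line bundle of degree $g-1$ has no sections, so $\cA^\times$ contains scalar connections. By analytic Fredholm theory on complex lines, $\cA^\times$ is open, dense, and connected, and the scalar connections in it form a connected set. By Lemma~\ref{lem:cancel}(ii),
\[
r(A)=\lim_{\ell\to0}\delta^+_\ell(A\dbl A)\big/\delta^-_\ell(A\dbl A)
\]
is positive and continuous on $\cA^\times$. For tame $A$ it equals the ratio of the $\delta^\pm(A\dbl A)$. Fix a unitary identification of $R_+$ and $R_-$ as vector spaces. On scalar connections we then have $\cL_+=\cL_-$ and $r=1$. In particular the two lines have the same parity everywhere.

We claim that there is a unique holomorphic isomorphism $\theta\colon\cL_-\to\cL_+$ over $\cA^\times$ which has $\|\theta\|^2=r$ and is the identity on scalar connections. A holomorphic function of modulus one on a connected set is constant. This gives uniqueness, and it shows that any solution of $\|\theta\|^2=r$ can be rescaled to be the identity on scalar connections.

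For existence we may take $\Sigma$ connected. Quillen \cite{Q} proves that for smooth $A$ on a closed surface, $\delta(A)^2=e^{-q(A)}|h(A)|^2$, where $h$ is holomorphic and $q(A)$ is a universal multiple of $\int\tr_R(A\wedge*A)$. By \eqref{eq:free} the function $q$ is the same for $R_+$ and $R_-$, so $\delta^+/\delta^-=|h_+/h_-|$. A continuous function on a ball in a Banach space which is pluriharmonic on a dense subspace is pluriharmonic, and so is the real part of a holomorphic function. Applying this to $\log r$, we see that $h_+/h_-$ extends holomorphically to $\cA^\times$. It is the required $\theta$ when $\Sigma$ is closed.

If $\Sigma$ has boundary, then $\cA^\times=\cA_\Sigma$. Near a given point choose a smooth $A'$, nonzero vectors $T'_\pm\in\cL_\pm(A')$, and holomorphic frames $T_\pm$ of $\cL_\pm$. By \eqref{eq:four},
\[
r(A)\,\frac{\|T_-\|^2}{\|T_+\|^2}=\text{const}\cdot\Bigl|\frac{h_+}{h_-}(A\dbl A')\;\frac{\Tr T_-'^*T_-}{\Tr T_+'^*T_+}\Bigr|^2 .
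\]
So $\theta$ exists locally. Local solutions differ by constant phases, and $\cA_\Sigma$ is simply connected. This proves the claim.

For tame $A\in\cA^\times$ choose a normalized $T_-\in\cL_-(A)$. Then $T_+=\theta T_-$ is normalized, and we set
\[
\Xi_\Sigma(A)\rho=(-1)^{|T_-||\rho|}\,T_+\,\rho\,T_-^*,\qquad\rho\in\cK(Y_0).
\]
This does not depend on the phase of $T_-$. Off $\cA^\times$ we set $\Xi=0$. Then (i) holds.

Isomorphisms, disjoint unions, mirrors, and compositions each carry $\theta$ to a holomorphic isomorphism which is the identity on scalar connections and has the required norm. For mirrors, note that both $T\mapsto T^*$ and the change of orientation are antiholomorphic. For compositions, use Lemma~\ref{lem:sew}(iii) to define the isomorphism, and Lemma~\ref{lem:sew}(ii) and density of smooth connections to compute its norm. By uniqueness all these operations preserve $\theta$. With Lemma~\ref{lem:sew}(ii) this gives naturality and (ii). The sign in the definition of $\Xi$ is the one the Koszul rule requires for tensor products.

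A gauge transformation $k$ as in (iii) acts holomorphically and isometrically on $\cL_\pm$ and preserves $r$. So it multiplies $\theta$ by a constant, which is a character of the group of such $k$. Since $G$ is 2-connected, this group is generated by elements uniformly close to $1$. The coroots and their conjugates span $\fg$, so each such element is a product of factors $\exp(\varphi\,\xi)$, where $\xi\in\fg$ is conjugate to $-\xi$ and $\varphi$ is a real $\cC^\alpha$ function which is locally constant on the boundary. The element $\exp(\varphi\xi/2)$ is conjugate to its inverse, so the character is trivial on its square. This proves (iii).
\end{proof}

\subsection*{Yang-Mills holonomy and rough connections}

From now on connections take values in $\fg$. Embed $G$ in a unitary group and let $|\cdot|$ be the operator norm. Assume $\Sigma$ is connected, and let $\PP$ be $\mu_\Sigma$ normalized to have mass one.

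A \emph{ball} is a metric ball in $\Sigma$ of small radius. It is convex, even at the boundary. On a ball $B$, formula \eqref{eq:YM} with the product over the bounded faces of a connected graph defines a probability law $\PP_B$, compatible with restriction to smaller balls. Under $\PP_B$ the loops in such a graph have a basis, one around each bounded face $\phi$, whose holonomies are independent with densities $p_{|\phi|}$ \cite{Dr,L2}.

\begin{lemma}\label{lem:dom}
If the disjoint balls $B_1,\dots,B_n$ have total area at most $|\Sigma|/2$, then the joint law of the restrictions of $U$ to them is at most $C\bigotimes_j\PP_{B_j}$, with $C$ independent of the balls and of $n$. The boundary holonomies $(u_0,u_1)$ have a bounded joint density.
\end{lemma}

\begin{proof}
Finitely many paths in $B_j$ lie in a graph which fills a convex polygon in $B_j$. The complement of the polygons is connected, so these graphs extend to a graph on $\Sigma$ with exactly one further face. Its factor in \eqref{eq:YM} is at most $\sup p_{|\Sigma|/2}$. Integrate out the added edges. For the last statement use a graph with a single face.
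\end{proof}

For a geodesic triangle in a ball $B$ of radius $r$, put $N(x,y,z)=|U(xyzx)-1|$. Under $\PP_B$ its $L^q$ norm is at most $C\sqrt{q\cdot\text{area}}$. Moving a vertex of a polygon from $x$ to $x'$ changes the holonomy by that of two triangles, each of area at most $Cr\,d(x,x')$. So by Kolmogorov's criterion, $U(oxyo)$ and $U(oxo')$ have versions which are continuous in $x,y$. Let $o,o'$ range over the centers of a finite cover by balls, including a base point on each boundary circle. These versions define a continuous principal bundle $P\to\Sigma$, framed at the base points. They also define a continuous \emph{transport} $W(x,y)\colon P_y\to P_x$ for nearby $x,y$, which is multiplicative along geodesic segments.

The same bound on increments gives $\|\sup N\|_{L^q}\le Cr\sqrt q$ by Dudley's inequality. A triangle of diameter about $2^{-j}r$ lies in one of $C4^j$ balls of comparable radius. Summing over $j$, we find that $\sup(N/\diam^\alpha)$ has $L^q$ norm at most $Cr^\kappa\sqrt q$. Therefore
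\begin{equation}\label{eq:tail}
\PP_B\bigl(N>\diam^\alpha\text{ for some triangle in }B\bigr)\le C\exp(-c\,r^{-2\kappa}).
\end{equation}
By Lemma~\ref{lem:dom} and Borel-Cantelli, almost surely $N\le\diam^\alpha$ for all sufficiently small triangles in $\Sigma$.

A \emph{H\"older gauge} is a continuous trivialization of $P$ in which $|W(x,y)-1|\le\text{const}\cdot d(x,y)^\alpha$. We build one from large scales to small, as Chevyrev \cite{Ch} does on the lattice. The next two lemmas are applied after rescaling the metric by a large factor, and their constants do not depend on that factor.

\begin{lemma}\label{lem:gauge}
Let $W$ be a transport on the trivial bundle over $\Sigma$, or over a ball. Suppose $|W(x,y)-1|\le\epsilon$ and $N\le\epsilon\diam^\alpha$ at distances up to $3$, with $\epsilon$ small. Then there is a continuous $G$-valued function $k$, depending continuously on $W$, such that
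\[
|k-1|\le C\epsilon,\qquad |k(x)^{-1}W(x,y)k(y)-1|\le C\epsilon\,d(x,y)^\alpha\quad\text{for }d(x,y)\le3.
\]
\end{lemma}

\begin{proof}
Let $\pr$ be the nearest point projection from nearby matrices to $G$. It is Lipschitz and commutes with left translation. Put $r_n=\lambda^n$, with $\lambda<1/3$ to be chosen. At step $n$ take an $r_n$-net $\{x_j\}$ and a partition of unity $\{\chi_j\}$ subordinate to the balls $B(x_j,2r_n)$, with $\sum_j|\chi_j(x)-\chi_j(y)|\le Cd(x,y)/r_n$. Define $k_0=1$ and
\[
k_{n+1}(x)=\pr\sum_j\chi_j(x)\,W(x,x_j)\,k_n(x_j).
\]
Let $m_n$ be the supremum of $|W(x,y)k_n(y)-k_n(x)|$ over $d(x,y)\le3r_n$. Then $m_0\le\epsilon$. The sum above is within $m_n$ of $k_n(x)$, so $|k_{n+1}-k_n|\le Cm_n$.

Suppose $d(x,y)\le3r_{n+1}$. In
\[
W(x,y)k_{n+1}(y)=\pr\sum_j\chi_j(y)\,W(x,y)W(y,x_j)\,k_n(x_j),
\]
replace $W(x,y)W(y,x_j)$ by $W(x,x_j)$, at a cost of $C\epsilon r_n^\alpha$. Then replace $\chi_j(y)$ by $\chi_j(x)$. Since the differences sum to zero, this costs $C_1\lambda m_n$, with $C_1$ independent of $\lambda$. Hence $m_{n+1}\le C_1\lambda m_n+C\epsilon r_n^\alpha$. Choose $\lambda$ with $C_1\lambda\le\lambda^\alpha/2$. By induction $m_n\le C\epsilon r_n^\alpha$, and $k=\lim k_n$ has the stated properties.
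\end{proof}

Since $G$ is simply connected, $P$ has a continuous section. Lemma~\ref{lem:gauge}, applied at a small enough scale, shows that almost surely there is a H\"older gauge.

To pass from transport to connection we average difference quotients. For a function $w$ of pairs of points define the 1-form
\[
(M_\sigma w)(x)=\frac1{\pi\sigma}\int_{|v|=1}w(x,\exp_x\sigma v)\,v^\flat\,dv .
\]
The parameter $\sigma$ runs through the lengths which are powers of $2$ in the original metric. If $W$ is the transport of a smooth connection, then $M_\sigma\log W$ converges to that connection.

\begin{lemma}\label{lem:conn}
Suppose $|W(x,y)-1|\le\epsilon\,d(x,y)^\alpha$ at distances up to $2$, with $\epsilon$ small, on a closed surface or on $B_{10}$. Then $A=\lim_{\sigma\to0}M_\sigma\log W$ exists, on the closed surface or on $B_6$ respectively. For $\kappa<s\le1/5$ and $\sigma\le1$,
\[
\|A\|_{\cC^{-s}}\le C\epsilon,\qquad\|A-M_\sigma\log W\|_{\cC^{-s}}\le C\epsilon\,\sigma^{s-\kappa}.
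\]
Two H\"older gauges differ by a $\cC^\alpha$ map $k$, and their connections are related by $A'=k\cdot A$.
\end{lemma}

\begin{proof}
Let $\varphi_\sigma$ be the geodesic flow on the unit tangent bundle, and put $w_\sigma(x,v)=\log W(x,\exp_x\sigma v)$. Multiplicativity gives $w_{2\sigma}=w_\sigma+w_\sigma\circ\varphi_\sigma+O(\epsilon^2\sigma^{2\alpha})$. So up to a uniform error $O(\epsilon^2\sigma^{2\alpha-1})$, the difference $(M_{2\sigma}-M_\sigma)\log W$ is
\[
\Gamma=\frac1{2\pi\sigma}\int_{|v|=1}(w_\sigma\circ\varphi_\sigma-w_\sigma)\,v^\flat\,dv.
\]
We have $\|\Gamma\|_\infty\le C\epsilon\sigma^{-\kappa}$. As the flow preserves Liouville measure, we can move it onto a test vector field $J$, which gives $|\langle\Gamma,J\rangle|\le C\epsilon\sigma^{1-\kappa}\|J\|_{W^{1,1}}$. Interpolating, $\|\Gamma\|_{\cC^{-s}}\le C\epsilon\sigma^{s-\kappa}$. Now sum the geometric series.

If $W'(x,y)=k(x)W(x,y)k(y)^{-1}$ and both gauges are H\"older, then $k\in\cC^\alpha$ and
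\[
\log W'(x,y)=k(x)\log W(x,y)\,k(x)^{-1}-\bigl(k(y)-k(x)\bigr)k(x)^{-1}+O\bigl(d(x,y)^{2\alpha}\bigr).
\]
The estimate just proved also shows that $M_\sigma\bigl(k(y)-k(x)\bigr)$ converges in $\cC^{-1/5}$, and its weak limit is $dk$. Multiplication by $k$ is continuous on $\cC^{-1/5}$, so $A'=k\cdot A$.
\end{proof}

If $\Sigma$ has boundary, pull $W$ back to the double by the folding map. A short segment folds to a broken segment, and a small triangle to at most three triangles, so our bounds persist up to a constant. The resulting connection is invariant under reflection. It is therefore $A\dbl A$ for a unique $A\in\cA_\Sigma$.

Write $\tau$ and $\Theta$ for the quantities \eqref{eq:tau} of $A\dbl A$. Call $o\in\Sigma$ \emph{good at scale $\ell$} if $N\le\diam^\alpha$ for all triangles in $B(o,20\ell)$. At a good point, rescale and apply Lemma~\ref{lem:gauge} on $B_{10}$ in the double, starting from the radial gauge, with $\epsilon=C\ell^\alpha$. By Lemma~\ref{lem:conn} we obtain a gauge in which a cutoff $a$ of the connection, equal to it on $B_5$, has $\|a\|\le C\ell^\alpha$. So by Lemma~\ref{lem:local} the random variable
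\[
\xi(o,\ell)=\bigl(\tau(o,\ell)-\tau_0(o,\ell)\bigr)\,1_{\{o\text{ good}\}}
\]
depends only on the holonomy in $B=B(o,20\ell)$, and
\begin{equation}\label{eq:xi}
|\xi(o,\ell)|\le C\ell^{2\alpha}.
\end{equation}

\begin{lemma}\label{lem:mean}
There is a real number $c_R$ such that $\EE_B\,\xi(o,\ell)=c_R\ell^2+O(\ell^{2+\kappa})$, uniformly for $o$ farther than $20\ell$ from the boundary.
\end{lemma}

\begin{proof}
We work in the rescaled coordinates, and first show that $da$ is white noise to leading order. Precisely, for $\psi,\psi'\in C_c^\infty(B_4)$,
\begin{equation}\label{eq:cov}
\EE_B\Bigl[\int\psi\,da^i\int\psi'\,da^j;\ \text{good}\Bigr]
=\ell^2\langle e_i,e_j\rangle\int\psi\psi'\,dx+O\bigl(\ell^{2\alpha+1/18}\|\psi\|_{C^3}\|\psi'\|_{C^3}\bigr).
\end{equation}
Scale so that both $C^3$ norms are one. Let $J$ be the divergence-free vector field with $\langle\beta,J\rangle=\int\psi\,d\beta$ for all 1-forms $\beta$. Take $\sigma$ comparable to $\ell^{1/3}$. Let $w(x,y)=\log U(oxyo)$, where $\log$ is extended to a bounded function on $G$ which is odd under inversion almost everywhere.

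On the good event, the logarithm of the transport in our H\"older gauge is
\[
w(x,y)+\log k(y)-\log k(x)+O(\epsilon^2),
\]
with $k$ from Lemma~\ref{lem:gauge}. Moving the geodesic flow onto $J$ and using $\operatorname{div}J=0$, we see that the terms in $\log k$ contribute $O(\epsilon\sigma)$ to the pairing of $M_\sigma$ with $J$. By Lemma~\ref{lem:conn}, then,
\[
\langle a,J\rangle=\langle M_\sigma w,J\rangle+O(\epsilon\sigma^{1/6}+\epsilon^2/\sigma)=\langle M_\sigma w,J\rangle+O(\ell^{\alpha+1/18}),
\]
while $\langle a,J\rangle=O(\ell^\alpha)$. So in \eqref{eq:cov} we may replace $a$ by $M_\sigma w$. By \eqref{eq:tail} we may then drop the restriction to the good event.

Let $n_{xy}$ be the winding number function of the triangle $oxy$. Two such triangles form a graph with boundedly many faces, and each is a word of bounded length in the independent loops around those faces. Linearizing these words gives
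\[
\EE_B\,w^i(x,y)\,w^j(x',y')=\ell^2\langle e_i,e_j\rangle\int n_{xy}\,n_{x'y'}\,dx+O(\ell^3).
\]
Thus the covariance is $\ell^2\langle e_i,e_j\rangle\int\psi_\sigma\psi'_\sigma\,dx+O(\ell^3/\sigma^2)$, where $\psi_\sigma=\langle M_\sigma n,J\rangle$.

To compare $\psi_\sigma$ with $\psi$, let $\omega$ be a smooth 2-form and $\beta$ its primitive in radial gauge, so that $\|\beta\|_{L^1}\le C\|\omega\|_{L^2}$. By Stokes' theorem $\int n_{xy}\,\omega=\int_x^y\beta$. Moving the flow onto $J$ once more, we find
\[
\int\psi_\sigma\,\omega=\langle\beta,J\rangle+O(\sigma\|\beta\|_{L^1})=\int\psi\,\omega+O(\sigma\|\omega\|_{L^2}).
\]
So $\|\psi_\sigma-\psi\|_{L^2}\le C\sigma$, and \eqref{eq:cov} follows.

Fix $\chi\in C_c^\infty(B_4)$ equal to one on $B_3$. The operator $d$ has a bounded right inverse over $B_3$ from $\cC^{-6/5}$ to $\cC^{-1/5}$. So by Lemma~\ref{lem:local}, on the good event
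\[
\xi=\hat Q(\chi\,da)+O(\ell^{3\alpha})
\]
for a fixed quadratic form $\hat Q$ which is bounded for the $\cC^{-6/5}$ norm. Let $S_n$ be a smooth truncation to Fourier modes of frequency at most $n$. Since $\|\chi\,da\|_{\cC^{-31/30}}\le C\ell^\alpha$, replacing $\chi\,da$ by $S_n(\chi\,da)$ costs $O(\ell^{2\alpha}n^{-1/6})$. The truncated form is a sum of $O(n^4)$ products as in \eqref{eq:cov}, with bounded coefficients and with test functions of $C^3$ norm $O(n^3)$.

Let $\mathsf w$ be $\fg$-valued white noise on $\TT$. It has a finite second moment in $\cC^{-31/30}$, so $c_R=\EE\,\hat Q(\chi\mathsf w)$ is finite, and truncation changes it by $O(n^{-1/6})$. Altogether
\[
\EE_B\,\xi=c_R\ell^2+O\bigl(\ell^{3\alpha}+\ell^{2\alpha}n^{-1/6}+n^{10}\ell^{2\alpha+1/18}\bigr).
\]
With $n=\ell^{-1/200}$ the error is $O(\ell^{2\alpha+1/1200})$, which is $O(\ell^{2+\kappa})$.
\end{proof}

\begin{proposition}\label{prop:Lp}
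Almost surely $A$ is tame, with nonrandom constants $b_0,b$ in \eqref{eq:tame}, and $\delta(A\dbl A)\in L^p(\mu_\Sigma)$ for every $p<\infty$.
\end{proposition}

\begin{proof}
By reflection symmetry $\Theta-\Theta_0=2\ell^{-2}\int_\Sigma(\tau-\tau_0)\,do$. Let $b_0,b_1$ be the constants \eqref{eq:tame} of the trivial connection on the double, put $b=b_1+2c_R|\Sigma|$, and let $E(\ell)=\Theta(\ell)-b_0\ell^{-2}-b$. For $\ell$ below a fixed small $\ell_0$ define
\[
S(\ell)=2\ell^{-2}\int_\Sigma(\xi-\EE_B\,\xi)\,do,\qquad
K(\ell)=\ell^{-2}\,\bigl|\{o\in\Sigma: o\text{ is not good at scale }\ell\}\bigr|.
\]
We apply Lemma~\ref{lem:mean} in the interior, and \eqref{eq:xi} in the boundary layer, whose area is $O(\ell)$. At points which are not good we use only $\tau\ge0$ and $\tau_0\le C$. The result is
\begin{equation}\label{eq:E}
E\ge S-CK-C\ell^\kappa,\qquad\text{and}\qquad E=S+O(\ell^\kappa)\ \text{ if }K=0.
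\end{equation}

Partition $\Sigma$ into $O(\ell^{-2})$ cells of diameter at most $\ell$, and surround each by a ball of radius $21\ell$. Sort the cells into a bounded number of classes so that the balls in each class satisfy the hypothesis of Lemma~\ref{lem:dom}. Under the product law, the contributions to $S$ of the cells in one class are independent, centered, and $O(\ell^{2\alpha})$. Their contributions to $K$ are independent, bounded, and nonzero with probability at most \eqref{eq:tail}. Use Hoeffding's inequality and Lemma~\ref{lem:dom} in each class, and H\"older's inequality across the classes. For all $\nu\ge0$ this gives
\begin{equation}\label{eq:moments}
\EE\,e^{\pm\nu S}\le C\exp\bigl(C\nu^2\ell^{4\alpha-2}\bigr),\qquad
\EE\,e^{\nu K}\le C\exp\bigl(C\ell^{-2}e^{C\nu-c\ell^{-2\kappa}}\bigr).
\end{equation}
The first bound implies $\EE|S|\le C\ell^{2\alpha-1}$. Almost surely $K=0$ for all small $\ell$. So by \eqref{eq:E} and Fubini's theorem, \eqref{eq:tame} holds almost surely with any $\eta<\kappa$.

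Since $\delta_{\ell_0}\le1$, formulas \eqref{eq:det} and \eqref{eq:E} give
\[
\delta(A\dbl A)^p\le C\exp\Bigl(\frac p2\int_0^{\ell_0}\bigl(CK(y)-S(y)\bigr)\frac{dy}y\Bigr).
\]
Apply Jensen's inequality for the probability measure $\kappa\,\ell_0^{-\kappa}y^{\kappa-1}dy$ on $(0,\ell_0)$. The expectation of the right hand side is then at most
\[
C\sup_{y\le\ell_0}\EE\exp\Bigl(C_p\,y^{-\kappa}\bigl(CK(y)-S(y)\bigr)\Bigr).
\]
This is finite by Cauchy-Schwarz and \eqref{eq:moments}, because $2\kappa<4\alpha-2$ and $y^{-\kappa}=o(y^{-2\kappa})$.
\end{proof}

\subsection*{Integration over connections}

It remains to fix the gauge on the boundary. Almost surely the holonomy $u$ of each boundary circle is a regular element of $G$. It then has a unique logarithm conjugate to a point of the open fundamental alcove, which depends continuously and equivariantly on $u$. Let $a_u$ be the corresponding constant connection on the circle. There is a unique trivialization of $P$ over the boundary which extends the frames at the base points and in which $W$ is the transport of $a_u$. It differs from the restriction of a given H\"older gauge by $\cC^\alpha$ loops. These extend over $\Sigma$, as $G$ is simply connected. So our boundary trivialization extends to a H\"older gauge, and in \eqref{eq:Z} we take $A$ to be the connection in such a gauge.

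By Proposition~\ref{prop:Xi}(iii), $\Xi_\Sigma(A)$ does not depend on the extension. A change of frames or of base points alters the boundary trivialization by a constant on each circle. So the integrand in \eqref{eq:Z} does not depend on those choices either. It is measurable, since for a fixed bound on triangles the gauge can locally be chosen to depend continuously on $W$, and $\delta$ is a limit of continuous functions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:Xi}(i) and~\ref{prop:Lp}, $\|\Xi_\Sigma(A)\|$ lies in every $L^p(\mu_\Sigma)$. For closed $X$ it equals $\delta^+(A)\delta^-(A)$, which proves (v).

Disintegrate $\mu_\Sigma=\int\mu_\Sigma^{u_1,u_0}\,du_1\,du_0$ over Haar measure, and put
\[
z_\Sigma(u_1,u_0)=\int\Xi_\Sigma(A)\,d\mu_\Sigma^{u_1,u_0}.
\]
The masses of the $\mu_\Sigma^{u_1,u_0}$ are bounded, by Lemma~\ref{lem:dom}. So Cauchy-Schwarz gives
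\[
\iint\|z_\Sigma\|^2\,du_1\,du_0\le C\int\|\Xi_\Sigma\|^2\,d\mu_\Sigma<\infty .
\]
The measure $\mu_\Sigma$ is invariant under changes of frame, so $z_\Sigma$ is equivariant in each variable. Hence it is the kernel of a Hilbert-Schmidt operator $\cH(Y_0)\to\cH(Y_1)$, and that operator is \eqref{eq:Z}. Naturality, (i), and (iii) follow from Proposition~\ref{prop:Xi} and \eqref{eq:YM}.

For (ii) use graphs on $\Sigma=\Sigma_2\circ\Sigma_1$ which contain $Y_1$, and gauge away all but one edge variable on each circle of $Y_1$. Then \eqref{eq:YM} shows that the two sides are jointly distributed by
\[
\mu_\Sigma^{u_2,u_0}=\int\mu_{\Sigma_2}^{u_2,u_1}\otimes\mu_{\Sigma_1}^{u_1,u_0}\,du_1 .
\]
Our H\"older gauges on the two sides agree along $Y_1$, so together they form a H\"older gauge on $\Sigma$. Its connection is $A_1+A_2$, since the construction in Lemma~\ref{lem:conn} is local. Therefore $\Xi_\Sigma=\Xi_{\Sigma_2}\Xi_{\Sigma_1}$ almost surely, and (ii) follows by Fubini's theorem. A bordism with nonempty boundary is the composite of a collar and its complement, so $Z(\Sigma)$ is of trace class.

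For (iv) write $\Cyl_t=Y\times[0,t]$, and consider first the flat connection $a_u$ on $\Cyl_t$. Its Cauchy data are the graph of $e^{-tD_u}$, where $D_u$ is $D_Y$ coupled to $a_u$. So $\cL_\pm$ is spanned by $e^{-tL_\pm}$, where $L_\pm\ge0$ is the second quantization of $|D_u|$. By Proposition~\ref{prop:Xi}, $\Xi_{\Cyl_t}(a_u)$ is the map $\rho\mapsto e^{-tL_+}\rho\,e^{-tL_-}$ times a positive scalar. The scalar is multiplicative and continuous in $t$, and at $t=1$ it is bounded in $u$. Thus pointwise multiplication by $\Xi_{\Cyl_t}(a_u)$ is a strongly continuous semigroup $Z_0(t)$ of positive operators on $\cH(Y)$. In particular $Z_0(1)$ has dense image.

Now let $\Sigma=Y\times[-1,1]$. The measure $\mu_\Sigma$ has mass one, and for $0<t<1$ it restricts to $\mu_{\Cyl_t}$ on $\Cyl_t$. Pull the transport back by the retraction $\Sigma\to\Cyl_t$, and let $A_t$ be the resulting connection. It is flat outside $\Cyl_t$. Frame $Y\times\{t\}$ by transport from $Y\times\{0\}$, and let $u(t)$ be its holonomy, which is Haar distributed. For bounded $F\in\cH(Y)$, Proposition~\ref{prop:Xi}(ii) gives
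\begin{equation}\label{eq:strip}
\bigl\langle Z_0(1)F,\,Z(\Cyl_t)Z_0(1)F\bigr\rangle=\int\bigl\langle (Z_0(t)F)(u(t)),\,\Xi_\Sigma(A_t)F(u(0))\bigr\rangle\,d\mu_\Sigma .
\end{equation}

Let $t\to0$. In a fixed H\"older gauge the pulled back transports converge uniformly, with a uniform H\"older bound. So do the gauge transformations which standardize the boundary. By Lemma~\ref{lem:conn}, $A_t\to A_0$ almost surely, where $A_0$ is equivalent to $a_{u(0)}$.

The proof of Proposition~\ref{prop:Lp} applies to $A_t$, with $b=b_1+2c_R|\Cyl_t|$ and with all constants independent of $t$. Indeed, $\tau=\tau_0$ at distance more than $20\ell$ from $\Cyl_t$, Lemma~\ref{lem:mean} applies at depth more than $20\ell$ inside $\Cyl_t$, and what remains is a layer of area $O(\ell)$. So the $\delta^\pm(A_t\dbl A_t)$ are bounded in every $L^p$. Also the integral in \eqref{eq:det} tends to zero in probability as $\ell\to0$, uniformly in $t$. Since $\delta_\ell$ and $\Xi/\|\Xi\|$ are continuous, $\Xi_\Sigma(A_t)\to\Xi_\Sigma(A_0)$ in $L^2(\mu_\Sigma)$. Finally $(Z_0(t)F)(u(t))\to F(u(0))$ in $L^2(\mu_\Sigma)$. Therefore \eqref{eq:strip} converges to $\langle F,Z_0(2)F\rangle=\|Z_0(1)F\|^2$.

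We have shown that $\langle F',Z(\Cyl_t)F'\rangle\to\|F'\|^2$ for a dense set of $F'$. By (ii) and (iii) the $Z(\Cyl_t)$ are commuting positive compact operators with a common kernel. On a joint eigenvector orthogonal to that kernel, the eigenvalue is positive and multiplicative in $t$. By the limit just found it is bounded near $t=0$, so it is an exponential. The exponents are bounded below and discrete, by compactness. Hence $Z(\Cyl_t)$ converges strongly to the projection onto the complement of the kernel. The same limit shows that this projection is the identity, which proves (iv).
\end{proof}

\begin{remark}
The theory needs no counterterm beyond those built into zeta function regularization. The roughness of the gauge field shows up there only as a nonrandom shift of $\zeta(0)$, proportional to the area. The anomaly condition enters twice: it cancels the quadratic ultraviolet terms in Lemma~\ref{lem:cancel}(ii), and it cancels the curvatures of the two determinant lines in Proposition~\ref{prop:Xi}. On a closed surface $\theta$ is the flat trivialization of their ratio. Its gauge invariance is the descent which the moment map of \cite{F1} obstructs when the trace forms differ. For groups which are not simply connected there are topologically nontrivial bundles and possibly global anomalies, and we have not treated them. Nor do we address the continuity of $Z$ in the metric, fermion masses, or the limit of infinite volume.
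\end{remark}

\end{document}
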